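\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}\newcommand{\GG}{\mathbb G}
\newcommand{\cK}{\mathcal K}\newcommand{\cN}{\mathcal N}\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}\newcommand{\cE}{\mathcal E}\newcommand{\cL}{\mathcal L}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}\newcommand{\se}{\mathsf e}
\newcommand{\bT}{\overline T}\newcommand{\bG}{\overline\Gamma}
\DeclareMathOperator{\CT}{CT}\DeclareMathOperator{\Per}{Per}\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ac}{ac}\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Exp}{Exp}
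\DeclareMathOperator{\Bun}{Bun}

\begin{document}
\title{Macdonald polynomials, arc spaces and Igusa zeta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth affine variety acted on by a reductive group $G$. Differential forms on the arc space of $X$ define a linear functional on the Macdonald polynomials of $G$. We compute it when a parabolic subgroup has an open orbit in $X$ which is cut out by a semi-invariant and has a suitably connected stabilizer. The Igusa zeta function of $X$ is then a finite product of binomials, and the functional is obtained by replacing each binomial with a ratio of $q$-Pochhammer symbols. This gives, in all Lie types, constant term identities for prehomogeneous vector spaces, Cauchy identities for multiplicity-free spaces, and product formulas for the structure constants attached to rigid triples of flags.
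\end{abstract}
\maketitle

\section{Introduction}

\subsection{Notations}
Let $G$ be a connected reductive group over $\CC$, with maximal torus $T$, Borel subgroup $B$, Weyl group $W$ and character lattice $\Lambda$. For a positive root $\alpha$ put $h_\alpha=\la\rho,\alpha^\vee\ra$. Put $O=\CC[[z]]$ and $F=\CC((z))$. For $n\in\ZZ$ and $r\ge1$ we write
$$(a;q)_n=\frac{(a;q)_\infty}{(aq^n;q)_\infty},\qquad [r]_n=\frac{(t^r;q)_n}{(qt^{r-1};q)_n}.$$
Note that $[1]_n=0$ for $n<0$. The Macdonald polynomials $P_\lambda$ of $G$ are taken with respect to the weight $D_G=\prod_\alpha(x^\alpha;q)_\infty/(tx^\alpha;q)_\infty$, the product being over all roots. By \cite{Ch}, the squared norm of $P_\lambda$ divided by that of $1$ is
$$N_\lambda=\prod_{\alpha>0}\frac{[h_\alpha+1]_{\la\lambda,\alpha^\vee\ra}}{[h_\alpha]_{\la\lambda,\alpha^\vee\ra}}.$$

\subsection{Periods of Macdonald polynomials}
Braverman, Finkelberg and Shiraishi \cite{BFS} found the Macdonald polynomials of $SL(N)$ in the de Rham complex of the arc space of one particular $G$-variety, the affine closure of the base affine space. We ask what happens for other $G$-varieties.

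Let $H\subset G$ be a connected reductive subgroup with maximal torus $T_H\subset T$. Let $S$ be a representation of $H$, and let $X=(S\times G)/H$, with $G$ acting on the right. For a $W$-invariant Laurent polynomial $P$ we define its \emph{period}
\begin{equation}\label{period}
\la P\ra_X=\frac1{\CT D_H}\,\CT\Big[P(y)\,D_H(y)\prod_\sigma\frac{(ty^\sigma;q)_\infty}{(y^\sigma;q)_\infty}\Big].
\end{equation}
Here $y\in T_H$, $\CT$ is the constant term, and $\sigma$ runs over the weights of $S$. The product is expanded by degree in $S$; below at most one degree contributes. The weight in \eqref{period} is the character of the de Rham complex of the arc space of the stack $X/G$. Structure constants, branching coefficients and the coefficients of Cauchy kernels are all periods.

\subsection{Rigid pairs and their zeta functions}
Let $Q\supset B$ be a parabolic subgroup. Suppose that some regular $Q$-semi-invariant function on $X$ is non-zero exactly on one $Q$-orbit $X^\circ=x_0Q$. We call $(X,Q)$ \emph{rigid} if moreover the stabilizer $R$ of $x_0$ satisfies one of the following conditions:
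\begin{enumerate}
\item[(a)] the map $Q\to X^\circ$ has a rational section (for instance, $R$ is connected solvable, or a product of groups $GL_n$, $SL_n$, $Sp_{2n}$);
\item[(b)] $R$ is connected and reductive, with simply connected derived group.
\end{enumerate}
In both cases $R$ is connected. The pair $(X,B)$ is rigid exactly when $X$ is spherical with connected generic stabilizer in $B$. For $Q\ne B$ the variety $X$ need not be spherical.

Let $\Lambda_X$ be the lattice of weights of the $Q$-semi-invariant rational functions $f_\xi$, normalized by $f_\xi(x_0b)=\xi(b)$. Let $\Lambda_X^+$ consist of those $\xi$ for which $f_\xi$ is regular, and let $\Lambda_X^\vee$ be the dual lattice. For $x\in X^\circ(F)$ we define its valuation and angular component by
$f_\xi(x)=z^{\la\xi,\val x\ra}(\xi(\ac x)+O(z))$. The \emph{Igusa zeta function} of $X$ is the motivic integral
$$Z_X(u)=\int_{X(O)}u^{\val x}\,dx,$$
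evaluated by the $\chi_y$-genus, with $t^{-1}$ the class of the affine line. Suppose that its analogue over $\mathbb F((z))$ is a fixed rational function of $u$ and $t=1/|\mathbb F|$ for all finite fields $\mathbb F$ of large characteristic. Then $Z_X$ is that function, by Katz's theorem \cite{Ka}.

\begin{Thm}\label{main}
Let $(X,Q)$ be rigid.
\begin{enumerate}
\item There are integers $m(\theta,r)$, indexed by $0\ne\theta\in\Lambda_X^\vee$ and $r\ge1$ and almost all zero, such that
$$Z_X(u)=Z_X(0)\prod_{\theta,r}(1-t^ru^\theta)^{-m(\theta,r)}.$$
\item Let $\lambda$ be a dominant character of $Q$. If $\lambda\notin\Lambda_X^+$, then $\la P_\lambda\ra_X=0$. If $\lambda\in\Lambda_X^+$, then
$$\la P_\lambda\ra_X=N_\lambda\prod_{\theta,r}\,[r]_{\la\lambda,\theta\ra}^{\,m(\theta,r)}.$$
\end{enumerate}
\end{Thm}

Three special cases follow directly. In each, $m$ denotes the exponents of the corresponding zeta function.

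\begin{Cor}\label{cor}
\begin{enumerate}
\item Let $S$ be a representation of $G$ whose open orbit is the complement of an irreducible hypersurface $f=0$, with stabilizer as in \textup{(b)}. Let $\xi$ be the weight of $f$, and identify $\Lambda_S^\vee$ with $\ZZ$. Then for $k\geq0$
$$\CT\Big[x^{k\xi}D_G\prod_\sigma\frac{(tx^\sigma;q)_\infty}{(x^\sigma;q)_\infty}\Big]=\CT[D_G]\prod_{b,r}\,[r]_{bk}^{\,m(b,r)}.$$
\item Let $S$ be a multiplicity-free representation of $G$ with connected generic stabilizer in $B$, so that $\CC[S]=\bigoplus_{\lambda\in\Lambda_S^+}V_\lambda$. Then
$$\prod_\sigma\frac{(tx^{-\sigma};q)_\infty}{(x^{-\sigma};q)_\infty}=\sum_{\lambda\in\Lambda_S^+}\ \prod_{\theta,r}\,[r]_{\la\lambda,\theta\ra}^{\,m(\theta,r)}\ P_\lambda(x).$$
\item Let $Q_1,Q_2,Q_3$ be parabolic subgroups of a simply connected group $G$. Suppose that an invariant section of a line bundle on $\prod_iG/Q_i$ is non-zero exactly on one orbit, whose stabilizer in the adjoint group is connected solvable or as in \textup{(b)}. Then for all dominant characters $\lambda_i$ of $Q_i$, the ratio $\CT[P_{\lambda_1}P_{\lambda_2}P_{\lambda_3}D_G]/\CT D_G$ is zero or the product in Theorem~\ref{main}\textup{(2)}.
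\end{enumerate}
\end{Cor}

For (3) one applies the theorem to the diagonal copy of the adjoint group in $G^3/Z(G)$. Explicit instances for $\Lambda^3\CC^7$, $E_6$ and $G_2$ are given in Section~\ref{S:ex}.

Several cases of Theorem~\ref{main} were known. The spaces of matrices and of skew-symmetric matrices give Macdonald's Cauchy identity and one of his Littlewood identities \cite[Ch.~VI]{M95}. The group case is the norm formula. Classical symmetric spaces such as $Sp_{2n}\backslash GL_{2n}$ give integrals conjectured by Rains and proved by Rains and Vazirani \cite{RV}, whose method also uses affine Hecke algebras. Stanley \cite{St} conjectured that in type $A$ the Jack structure constants factor whenever the Littlewood--Richardson coefficient is $1$. Corollary~\ref{cor}(3) is a statement of this kind for every root system, under the stronger hypothesis of rigidity.

Product formulas for $Z_X$ were found by Igusa \cite{Ig} for many prehomogeneous spaces. For large classes of spherical varieties they are due to Sakellaridis \cite{Sak} and Sakellaridis--Wang \cite{SW}, and there $Z_X$ is a ratio of local $L$-factors. So for spherical $X$, part (2) is a $(q,t)$-deformation of the relation between periods and $L$-functions in \cite{BZSV}. Related identities arise in physics as dualities of half-indices \cite{GO}.

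We do not treat singular $X$, so the conjecture of \cite{BFS} is not addressed here. Nor do we treat disconnected stabilizers or unequal parameters.

\subsection{Idea of the proof}
We let $\lambda$ vary continuously. The period is then $Z_X(q^\lambda)$, times an explicit factor, times a step function $c(\lambda)$. At a wall $c$ jumps by a ratio of two ramified zeta integrals, and we compute this ratio on a moduli space of maps from $\PP^1$.

Hodge classes twisted by a fractional weight, and their jumps, appear in \cite{KW,DV}. The operators of Section~\ref{S:hecke} are versions of those in \cite{AMSS,KW,SSV}. Section~\ref{S:one} follows Casselman's method \cite{Ca}, and the moduli space of Section~\ref{S:glob} is a variant of the zastava models of \cite{SW}.

\subsection{Organization of the paper}
Section~\ref{S:hodge} extends the period to functions on a loop space. Section~\ref{S:hecke} collects facts about Hecke operators with fractional weights. In Section~\ref{S:one} we show that the extended period is proportional to a zeta integral. In Section~\ref{S:glob} we compute the ratio which governs the jumps. Theorem~\ref{main} is proved in Section~\ref{S:wall}, and Section~\ref{S:ex} contains examples.

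\section{Hodge functions on loop spaces}\label{S:hodge}

\subsection{Functions}
A \emph{function} on a variety is a class in the Grothendieck group of mixed Hodge modules \cite{Sai}, with cyclotomic coefficients. Functions can be multiplied, pulled back, and integrated along fibers by $!$-direct image. We write $p=t^{-1}$ for the class of the affine line, and we invert all $1-t^n$. Total integrals are evaluated in $\ZZ((t))$ by the $\chi_y$-genus.

A function is \emph{invariant} under a connected group if it is a combination of classes of equivariant modules. Equivariant modules form a full subcategory closed under subquotients. Hence an identity between invariant functions also holds equivariantly. We freely pass to finite covers of tori.

A function has \emph{order} $\ge n$ if it is a combination of extensions by zero of variations of Hodge structure on smooth subvarieties $Z'$, with $\operatorname{gr}_F^k=0$ for $k+\dim Z'>-n$. Restriction and integration do not lower the order.

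\subsection{Characters}
For $\lambda\in\Lambda_\QQ$ let $\cK_\lambda$ be the Kummer local system on $T$. A function on a $T$-torsor $\widetilde Z\to Z$ is \emph{$\lambda$-twisted} if it transforms under $T$ by $\cK_\lambda$. Suppose that a second torus acts, and that $Z$ is projective over a representation contracted by one of its cocharacters.

Let $\varphi$ be $\lambda$-twisted and invariant under the second torus, and let $\xi\in\lambda+\Lambda$. Take the equivariant Euler characteristic of $\operatorname{gr}^F\mathrm{DR}$ of the Verdier dual of $\varphi$, with $-t$ marking the degree of forms. Its part of weight $\xi$, divided by $(p-1)^{\dim T}$, is denoted by $\chi(\varphi;x^\xi)$. We extend this linearly in the second argument. A linear coordinate on a line of weight $e$ is given the character $e$.

By Saito's theory (see also \cite{BSY}), $\chi$ commutes with proper direct images and is multiplicative on external products. It is $O(t^{n-\dim T})$ or smaller if $\varphi$ has order $\ge n$. The following formula fixes all conventions. Let $Z$ be smooth and let $j$ be the inclusion of the complement of a normal crossing divisor $D$. Let $s$ be an invariant trivialization there of the line bundle $L_{N\lambda}$, let $\cK$ be the Kummer sheaf defined by $s^{1/N}$, and put $D_\lambda=\operatorname{div}(s)/N$. Then
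\begin{equation}\label{snc}
\chi(j_!\cK;x^\xi)=p^{\dim Z}\sum_i(-t)^i\chi\big(Z,\Omega^i(\log D)(\lfloor D_\lambda\rfloor)\otimes L_{\xi-\lambda}\big).
\end{equation}
For $j_*\cK$ one replaces $\lfloor D_\lambda\rfloor$ by $\lceil D_\lambda\rceil-D$.

\subsection{Loop spaces}
Functions on loop spaces are pulled back from finite truncations. Unless stated otherwise, they have bounded support and are invariant under loop rotation, for which $z$ has weight $q$. Multiplying by a Haar measure we get \emph{densities}. Densities can be translated, and pushed forward along smooth maps, by the change of variables formula \cite{CL}. Neither operation lowers the order. If $f$ is a non-zero regular function, the part of a given density on which $f$ has valuation $\geq n$ has order tending to infinity with $n$.

We may assume that a central cocharacter of $G$ lies in $H$ and acts on $S$ with weight one. Indeed, replace $G,H,Q$ by their products with $\GG_m$, which scales $S$. This preserves $X$, $Z_X$ and rigidity, and it separates the degrees in \eqref{period}.

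Put $M=S\times G$. Let $I\subset G(O)$ and $I_H\subset H(O)$ be Iwahori subgroups containing $T$ and $T_H$, the first being the preimage of $B$. Normalize the Haar measure on $M(F)$ by $\vol(S(O)\times I)=1$. Let $\cS_\lambda$ be the space of functions on $M(F)$ which are left $I_H$-invariant and transform under $I$ on the right by $\cK_\lambda$.

Such a function $\varphi$ lives on a $T$-torsor over the product of a quotient of lattices $S''/S'$ in $S(F)$ and a Schubert variety in $G(F)/I$. We define $\chi(\varphi;E)$ to be its character there, multiplied by $\vol(S')\prod_e(1-te)/(1-e)$, where $e$ runs over the weights of $S'$. This does not depend on the lattices. Finally, put
$$\Per(\varphi;E)=\CT\big[\chi(\varphi;E)D_H^+\big],\qquad D_H^+=\prod_{a>0}\frac{1-e^a}{1-te^a},$$
where $a$ runs over the positive real affine roots of $H$. All expressions are expanded first in $t$, with coefficients Laurent series in fractional powers of $q$. The central cocharacter ensures that $\CT$ is a finite sum in each degree in $t$.

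We write $\se_J$ for the Haar probability density of a subgroup $J$. For subgroups of $I$ it is twisted by $\cK_\lambda$.

\begin{Lem}\label{left}
For $w$ in the extended affine Weyl group of $H$, we have $\Per(\se_{I_H}*\delta_w*\varphi;E)=\Per(\varphi;E)$, where $\varphi$ is regarded as a density.
\end{Lem}

\begin{proof}
An element of length zero acts on $\chi(\varphi;E)$ by the corresponding substitution, and it preserves $D_H^+$ and $\CT$. Let $s$ be the reflection in a simple affine root $a$, let $T_s$ be the indicator function of $I_HsI_H$, and put $g=(1-te^{-a})/(1-e^{-a})$. Localization on $\PP^1$ gives
$\chi((1+T_s)*\varphi;E)=p\,(1+s)\big(g\,\chi(\varphi;E)\big)$.
Now $D_H^+=gD'$ with $D'$ invariant under $s$, and $g+sg=1+t$. Hence $\Per((1+T_s)*\varphi;E)=(1+p)\Per(\varphi;E)$.
\end{proof}

\section{Hecke operators with fractional weights}\label{S:hecke}

\subsection{The operators}
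For $w$ in the extended affine Weyl group of $G$, let $T_w$ and $\bT_w$ be the $!$- and $*$-extensions of the rank one twisted local system on $IwI$. They are multiplicative when lengths add, and $\bT_w=p^{l(w)}T_{w^{-1}}^{-1}$. We write $T_\nu$ for $T_{z^\nu}$.

A twisted product with a Schubert line is locally an external product. So \eqref{snc} on $\PP^1$ gives $\chi(\varphi*T_w;E)=\chi(\varphi;T_wE)$, where
\begin{equation}\label{G}
T_w=w\prod_\beta G_\beta,\qquad
G_\beta x^\xi=p\,x^\xi\Big(1+(1-t)e^{-\beta}\,\frac{1-e^{-\lfloor n\rfloor\beta}}{1-e^{-\beta}}\Big),\quad n=\la\xi,\beta^\vee\ra.
\end{equation}
Here $\beta$ runs over the inversions of $w$ in the order given by a reduced word, and $z^\nu x^\xi=q^{\la\xi,\nu\ra}x^\xi$. For $\bT_w$ one replaces $\lfloor n\rfloor$ by $\lceil n\rceil-1$.

Write $Q=LU_Q$. Call a dominant rational character of $Q$ \emph{regular} if it is positive on the coroots of $U_Q$. Fix a central cocharacter $\mu$ of $L$ which is negative on the roots of $U_Q$. Call $m=z^\nu w$ \emph{positive} if $w\in W_L$ and $\nu$ is non-positive on the roots of $U_Q$.

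Let $\lambda$ be a dominant rational character of $Q$. Let $V(\lambda)$ be the span of the $x^\xi$ such that $\xi-\lambda$ is in the root lattice and $\xi$ is in the convex hull of $W\lambda$. Put $\varpi=p^{l(z^\mu)}q^{\la\lambda,\mu\ra}$.

\begin{Lem}\label{E}
\begin{enumerate}
\item There is a unique $E_\lambda\in V(\lambda)$, with coefficient $1$ at $x^\lambda$, such that $T_mE_\lambda=p^{l(m)}q^{\la\lambda,\nu\ra}E_\lambda$ for all positive $m=z^\nu w$.
\item If $\lambda$ is regular, then $\bT_\mu$ has a unique eigenvector $E_\lambda^-\in V(\lambda)$ with eigenvalue $\varpi$ and coefficient $1$ at $x^\lambda$.
\item Let $\lambda_0$ be regular and let $\epsilon>0$ be small. Then $E_{\lambda+\epsilon\lambda_0}=x^{\epsilon\lambda_0}E_\lambda$. If $\lambda$ is regular, then also $E_{\lambda-\epsilon\lambda_0}=x^{-\epsilon\lambda_0}E^-_\lambda$.
\end{enumerate}
\end{Lem}

\begin{proof}
Each $G_\beta$ sends $x^\xi$ to monomials on the segment from $\xi$ to its reflection. So positive elements preserve $V(\lambda)$. The finite parts of the inversions of $z^\mu$ are roots of $U_Q$. Therefore $T_\mu$ is triangular if we order the weights first by length and then by dominance. The same holds for $\bT_\mu$ with the dominance order reversed.

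The diagonal entries are $q^{\la\xi,\mu\ra}$ times powers of $t$, and $\la\xi,\mu\ra>\la\lambda,\mu\ra$ for $\xi\ne\lambda$. So $\varpi$ is a simple eigenvalue of $T_\mu$, and also of $\bT_\mu$ if $\lambda$ is regular. This gives (2) and defines $E_\lambda$.

For positive $m$, the operator $T_m$ commutes with $T_\mu$, and all its inversions satisfy $\la\lambda,\beta^\vee\ra\ge0$. By \eqref{G} it multiplies the coefficient of $x^\lambda$ by $p^{l(m)}q^{\la\lambda,\nu\ra}$. This proves (1).

Finally, shifting $\xi$ by $\epsilon\lambda_0$ does not change $\lfloor n\rfloor$, while shifting by $-\epsilon\lambda_0$ turns it into $\lceil n\rceil-1$. Now (3) follows from uniqueness.
\end{proof}

For $\lambda\in\Lambda$ this is the nonsymmetric Macdonald polynomial. We shall use the symmetrization formula \cite[Ch.~5]{M03}
\begin{equation}\label{sym}
\sum_{w\in W}T_wE_\lambda=p^{l(w_0)}\prod_{\alpha>0}\frac{1-t^{h_\alpha+1}q^{\la\lambda,\alpha^\vee\ra}}{1-t^{h_\alpha}q^{\la\lambda,\alpha^\vee\ra}}\ P_\lambda .
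\end{equation}

\subsection{Intertwiners}
Put $Y^\nu=p^{-l(z^\nu)/2}T_\nu$ for antidominant $\nu$, and extend multiplicatively. The Bernstein relations hold in the twisted setting in the following form \cite{Vi}. If the twist is integral on a simple coroot $\alpha^\vee$, then $T_{s_\alpha}$ and $Y^\nu$ satisfy the usual relation. Otherwise $T_{s_\alpha}Y^\nu=Y^{s_\alpha\nu}T_{s_\alpha}$ and $T_{s_\alpha}^2=p$.

Hence symmetric polynomials in $Y$ are central. There are intertwiners $\tau_w$, equal to $T_w$ plus terms lower in the Bruhat order. In the two cases above, $\tau_{s_\alpha}^2$ equals
$$p\,\frac{(1-tY^{\alpha^\vee})(1-t^{-1}Y^{\alpha^\vee})}{(1-Y^{\alpha^\vee})^2}\qquad\text{and}\qquad p$$
respectively. On $E_\lambda$ the element $Y^\nu$ acts by $q^{\la\lambda,\nu\ra}t^{\la\rho,\nu\ra}$, and this weight has trivial stabilizer in $W$. Put
$$\Psi(Y;u)=\prod_{\nu\in W\mu,\ \nu\ne\mu}\big(Y-u^\nu t^{\la\rho,\mu+\nu\ra}\big),\qquad \varpi(u)=p^{l(z^\mu)}u^\mu .$$

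\begin{Lem}\label{A}
\begin{enumerate}
\item $(\bT_\mu-\varpi(u))\Psi(\bT_\mu;u)$ annihilates any vector or covector on which the $Y^\nu$ act by $u^\nu t^{\la\rho,\nu\ra}$.
\item For regular $\lambda$ we have $\Psi(\bT_\mu;q^\lambda)E_\lambda=\Psi(\varpi;q^\lambda)A(\lambda)E^-_\lambda$, where
$$A(\lambda)=\prod_{\alpha>0:\ k=\la\lambda,\alpha^\vee\ra\in\ZZ_{>0}}\frac{(1-q^kt^{h_\alpha+1})(1-q^kt^{h_\alpha-1})}{(1-q^kt^{h_\alpha})^2}.$$
Moreover $\Psi(\varpi;q^\lambda)\neq0$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $w\in W$ have the roots of $U_Q$ as its inversions. Then $z^\mu=vw$ and $z^{w\mu}=wv$ for some $v$, with lengths adding, and $w\mu$ is dominant. Hence
$\bT_\mu=p^{l(z^\mu)/2}\,\bT_w^{-1}Y^{w\mu}\bT_w$. This proves (1).

We have $\Psi(\varpi;q^\lambda)\ne0$ because $\la\rho,\nu\ra\ne\la\rho,\mu\ra$ for $\nu\in W\mu\setminus\{\mu\}$. Since $w$ is the shortest element of $wW_L$, the projection of $E_\lambda$ to the $\varpi$-eigenline of $\bT_\mu$ is
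$\bT_w^{-1}\tau_wE_\lambda=p^{-l(w)}T_{w^{-1}}\tau_wE_\lambda$.
Its coefficient at $x^\lambda$ is its component in the $\varpi$-eigenline of $T_\mu$. For the same reason this component is $p^{-l(w)}\tau_{w^{-1}}\tau_wE_\lambda=A(\lambda)E_\lambda$.
\end{proof}

\section{Multiplicity one}\label{S:one}

\subsection{Zeta integrals}
The group $\Gamma=H\times Q$ acts on $M$ by $(h,b)(v,g)=(hv,hgb^{-1})$. The preimage $M^\circ$ of $X^\circ$ is one orbit $\Gamma/R$. Let $a:\Gamma\to M^\circ$ be the orbit map, and put $\bG=H\times L$. If $R$ is reductive, we choose the base point so that $R\subset\bG$.

Let $f=f_{\lambda_0}$ be a semi-invariant vanishing exactly on $X\setminus X^\circ$. The cone in $\Lambda_X^\vee$ dual to $\Lambda_X^+$ is strictly convex, and $\lambda_0$ is positive on it. For $\lambda\in\Lambda_{X,\QQ}$ and $\varphi\in\cS_\lambda$ put
$$Z(\varphi;u)=\int_{M^\circ(F)}\varphi\cdot\cK_\lambda(\ac)^{-1}\,u^{\val}.$$
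This series is supported in a translate of that cone. Its coefficients tend to zero $t$-adically, so we may substitute $u=q^\lambda$. The function $Z_X$ is proportional to $Z(1_{M(O)};u)$. For antidominant $\nu$ the double coset $Iz^\nu I$ is the product of $Iz^\nu$ with the $O$-points of the unipotent radical of $B$. Hence
\begin{equation}\label{Zeig}
Z(\varphi*T_\nu;u)=p^{l(z^\nu)}u^\nu Z(\varphi;u).
\end{equation}

\begin{Lem}\label{cut}
Over any bounded subset of $M^\circ(F)$ there is a function $\varrho$ on $\Gamma(F)$, with bounded support, whose integrals over the fibers of $a$ equal $1$. If $R$ is reductive, then $\varrho$ may instead be taken as the pull-back of such a function for $\bG\to\bG/R$.
\end{Lem}

\begin{proof}
In case (a), $a$ has sections $s_i$ on a finite Zariski cover. To a point $x$ assign the first chart for which the ideal of the complement has least valuation at $x$. Let $\varrho$ be the normalized indicator function of $s_i(x)R(O)$. For reductive $R$, do the same with $\bG\to\bG/R$.

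In case (b), the extended building of $R(F)$ is a closed convex subset of that of $\bG(F)$ \cite{La}. Let $o$ be the vertex fixed by $\bG(O)$. For $\gamma\in\bG(F)$ let $n(\gamma)$ be the point of the smaller building nearest to $\gamma^{-1}o$. Then $n(\gamma r)=r^{-1}n(\gamma)$ for $r\in R(F)$.

Choose a bounded polyhedral fundamental domain for $R(F)$ in the standard apartment. Since $\pi_1(R)$ is torsion-free, its points have connected stabilizers. Put $\varrho(\gamma)=\vol(\operatorname{Stab}n(\gamma))^{-1}$ if $n(\gamma)$ lies in this domain, and $\varrho(\gamma)=0$ otherwise. On bounded sets these conditions involve only the Schubert cells containing the translates of $\gamma^{-1}o$ by a bounded subset of $R(F)$. So they are constructible. Rotation fixes $o$ and the standard apartment, so $\varrho$ is invariant.
\end{proof}

In particular, every density with bounded support in $M^\circ(F)$ has the form $a_!\psi$.

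\begin{Lem}\label{retract}
Let $\cL$ be a linear functional on the functions on the affine flag variety of a connected reductive group. Suppose that $\cL(T_w*\psi)=p^{l(w)}\cL(\psi)$ for all $w$. Then $\cL(\psi)$ is a constant multiple of the integral of $\psi$.
\end{Lem}

\begin{proof}
Let $\psi$ be supported on the cell of $w$, and let $sw<w$. The $\PP^1$-fibration attached to $s$ maps the cell of $sw$ isomorphically onto the image of the cell of $w$. Let $\psi'$ be the function on the smaller cell with the same direct image as $\psi$. It has the same integral, and $(1+T_s)*\psi=(1+T_s)*\psi'$. Hence $\cL(\psi)=\cL(\psi')$. By induction we reach the cells of length zero. These are points, and they are permuted transitively by the elements of length zero.
\end{proof}

\begin{Prop}\label{one}
If $\lambda\in\Lambda_{X,\QQ}$ is dominant, there is a constant $c(\lambda)$ such that
$$\Per(\varphi;E_\lambda)=c(\lambda)\,Z(\varphi;q^\lambda)\qquad\text{for all }\varphi\in\cS_\lambda.$$
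If $\lambda$ is a dominant character of $Q$ outside $\Lambda_X$, then $\Per(\varphi;E_\lambda)=0$.
\end{Prop}

\begin{proof}
Let $\varphi$ be a left $I_H$-invariant density, with no condition on the right. Put $I_L=I\cap L(F)$ and
$$\Per_0(\varphi)=q^{-n\la\lambda,\mu\ra}\Per(\varphi*\delta_{z^{n\mu}}*\se_I;E_\lambda),\qquad n\gg0.$$
For large $n$ the density $\varphi*\delta_{z^{n\mu}}$ is right invariant under $U_Q^-(zO)$. For positive $m$ we have $m^{-1}U_Q(O)m\subset I$. The Iwahori factorization therefore gives
$$(\varphi*\delta_{z^{n\mu}}*\se_I)*\delta_m*\se_I=\varphi*\se_{I_L}*\delta_{mz^{n\mu}}*\se_I .$$
By Lemma~\ref{E}(1), $\Per_0$ is independent of $n\gg0$ and agrees with $\Per(\,\cdot\,;E_\lambda)$ on $\cS_\lambda$. The same lemma gives
\begin{equation}\label{right}
\Per_0(\varphi*\se_{I_L}*\delta_m)=q^{\la\lambda,\nu\ra}\Per_0(\varphi)
\end{equation}
for every $m=z^\nu w$ with $w\in W_L$, since $mz^{n\mu}$ is positive for large $n$.

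For $(h,b)\in\Gamma(F)$ let $\omega(h,b)$ be the product of $q^{\val\lambda(b^{-1})}$ and the inverse Kummer sheaf of the angular component of $b^{-1}$. For $\lambda\in\Lambda_{X,\QQ}$ this is the pull-back of $q^{\la\lambda,\val\ra}\cK_\lambda(\ac)^{-1}$. Consider the functional
$\cL(\psi)=\Per_0(a_!(\omega^{-1}\psi))$
on left $I_H$-invariant densities on $\Gamma(F)$.

Conjugation by $z^{-n\mu}$ moves any bounded subset of $U_Q(F)$ into $I$. So $\cL(\psi)$ depends only on the direct image of $\psi$ on the affine flag variety of $\bG$. By Lemma~\ref{left} and \eqref{right}, Lemma~\ref{retract} applies to $\cL$. Thus there is a constant $c$ with
\begin{equation}\label{haar}
\Per_0(a_!\psi)=c\int\omega\psi .
\end{equation}

If $\lambda\notin\Lambda_{X,\QQ}$, choose a cocharacter $\nu$ of $R$ on which $\lambda$ is non-zero. Translation of $\psi$ by $z^\nu$ does not change the left side of \eqref{haar}, and it multiplies the right side by a non-trivial power of $q$. So $c=0$. Note that a character of $Q$ lying in $\Lambda_{X,\QQ}$ lies in $\Lambda_X$, because $R$ is connected.

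By Lemma~\ref{cut} the proposition, with $\Per_0$ in place of $\Per$, now holds for densities with bounded support in $M^\circ(F)$. A general $\varphi$ is the sum of such a density and of its part where $f$ has valuation $\geq n$. The order of that part tends to infinity. Translation and averaging do not lower the order, so its contribution to both sides tends to zero $t$-adically.
\end{proof}

\section{From local to global}\label{S:glob}

\subsection{The two extensions}
From now on we replace $Q$ by the stabilizer of the line $\CC f$. This changes neither $X^\circ$, $\Lambda_X$ nor $Z_X$, and it makes $\lambda_0$ regular. The open $H$-orbit in $S\times G/Q$ is now affine, so $R$ is reductive by Matsushima's criterion. Condition (a) is inherited. In case (b) the group $Q$ does not change, because the open $H$-orbit was already affine.

Let $\lambda\in\Lambda_{X,\QQ}$. Let $\Delta_\lambda$ and $\nabla_\lambda$ in $\cS_\lambda$ be the $!$- and $*$-extensions of $\cK_\lambda(\ac)$ from $M^\circ(O)$ to $M(O)$. They are pulled back from $M$. Put $v_0=\vol M^\circ(O)=Z(\Delta_\lambda;u)$, so that
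\begin{equation}\label{c}
c(\lambda)=\Per(\Delta_\lambda;E_\lambda)/v_0 .
\end{equation}
Let $\Exp$ be the plethystic exponential. Define $g_\theta\in t\ZZ[[t]]$ and $\gamma_\lambda$ by
$$\frac{Z_X(u)}{Z_X(0)}=\Exp\Big(\sum_\theta g_\theta u^\theta\Big),\qquad
\gamma_\lambda(u)=\Exp\Big((1-p)\sum_{\la\lambda,\theta\ra\in\ZZ}g_\theta u^\theta\Big).$$

\begin{Prop}\label{gamma}
We have $\lim_{n\to\infty}\varpi(u)^{-n}Z(\nabla_\lambda*\bT_\mu^{\,n};u)=v_0\,\gamma_\lambda(u)$, in the $t$-adic topology on each coefficient.
\end{Prop}

\begin{proof}
Since $\bT_\mu^{\,n}=\bT_{n\mu}$, we rename $n\mu$ as $\mu$ and let $\mu\to\infty$ along its ray. We use the same letter for its image in $\Lambda_X^\vee$.

\emph{Step 1: the local function.} Put $M_\mu=S(O)\times\overline{G(O)z^\mu I}$. On $M_\mu$ the valuation lies in $\mu$ plus the cone dual to $\Lambda_X^+$. Let $f_0$ be the coefficient of $z^{\la\lambda_0,\mu\ra}$ in $f$.

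Write a point of $\overline{G(O)z^\mu I}$ as $kln$ with $k\in G(O)$, $l\in L(F)$, $n\in U_Q(F)$. By \cite[Theorem~3.2]{MV}, the Cartan coordinates of $l$ lie in the convex hull of $W\mu$. If $f_0\neq0$, this forces $l\in L(O)z^\mu$, and then $n\in U_Q(O)$. So the locus $f_0\ne0$ in $M_\mu$ is $M^\circ(O)z^\mu I$. The convolution map is proper, and it is bijective over this locus. Hence $\nabla_\lambda*\bT_\mu$ is the $*$-extension of $\cK_\lambda(\ac)$ from $\{f_0\ne0\}$.

In particular the coefficient of $u^\mu$ in $Z(\nabla_\lambda*\bT_\mu;u)$ is $v_0p^{l(z^\mu)}$. It remains to show that for fixed $d\ne0$ the coefficient of $u^{\mu+d}$ in
\begin{equation}\label{prod}
p^{-l(z^\mu)}\,Z(\nabla_\lambda*\bT_\mu;u)\,\gamma_\lambda(u)^{-1}
\end{equation}
tends to zero. We may assume that $\la\lambda_0,d\ra>0$.

\emph{Step 2: the moduli space.} Let $\eta\in\pi_1(\Gamma)$. Let $\cN_\eta$ be the stack of $\Gamma$-bundles of degree $\eta$ on $\PP^1$, together with a section of the associated $M$-bundle over $\PP^1\setminus\{0\}$. We require that the section lie in $M_\mu$ near $0$ and in $M^\circ$ at $\infty$. We consider those $\eta$ for which the total valuation of the section is $\mu+d$.

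The obstructions to extending a deformation of the data at $0$ lie in $H^1$ of a complex of bundles $\operatorname{Lie}\Gamma\to TM$, placed in degrees $-1,0$. This map is generically surjective, so the obstructions vanish. Thus $\cN_\eta$ is smooth over every truncation of $\Gamma(O)\backslash M_\mu$.

Pull back $\nabla_\lambda*\bT_\mu$, and remove the twist using the values of the semi-invariants at $\infty$. We get a complex $\cF$ on $\cN_\eta$. By smooth base change it is a $*$-extension from $\{f_0\neq0\}$.

\emph{Step 3: factorization.} Away from $0$ and from the finitely many points of $\GG_m$ where $f$ vanishes, the section is a reduction of the bundle to $R$. Conversely, start with an $R$-bundle on $\PP^1$. Modifying it at finitely many points by elements of $\Gamma(O)\backslash\Gamma(F)$ gives a $\Gamma$-bundle with a rational section. The fibers of this construction are products of twisted forms of $R(F)/R(O)$.

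Average the function $\varrho$ of Lemma~\ref{cut} over $\Gamma(O)$ and $R(O)$, and insert it at $0$ and at each zero of $f$. Its sums over these fibers are $1$. So $\int_{\cN_\eta}\cF$ becomes an integral over $R$-bundles and modifications. For symmetric configurations we use here that external powers of functions, with the action of the symmetric group, commute with integration \cite{MSS}.

The integral over modifications does not depend on the $R$-bundle, since the integrand is invariant under the connected group $R(O)$. All components of $\Bun_R(\PP^1)$ have the same non-zero mass, since they are related by Hecke correspondences. The map $\pi_1(R)\to\pi_1(\Gamma)$ has finite kernel, since $\operatorname{Pic}M^\circ$ is a quotient of the finite group $\operatorname{Pic}G$.

The Haar measure of $M(F)$ differs from the quotient of right Haar measures of $\Gamma(F)$ and $R(F)$ by the absolute value of a character of $\Gamma$ trivial on $R$. So the passage from sums to zeta integrals costs a power of $t$ which depends only on $\eta$. The point $0$ now contributes $Z(\nabla_\lambda*\bT_\mu;u)/v_0$. A point $w\in\GG_m$ contributes $Z_X(u)/Z_X(0)$, in which $u^\theta$ is multiplied by the Kummer sheaf of $w^{\la\lambda,\theta\ra}$. This sheaf records the effect of $w$ on the angular component at $0$.

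The sum over all configurations of points of a curve, with local factor $\Exp\mathcal B$, is $\Exp\int\mathcal B$; see \cite{Ge,Bi}. Indeed, both sides turn sums into products, and they agree by the K\"unneth formula when $\mathcal B$ is the class of a module. The integral of a Kummer sheaf over $\GG_m$ is $p-1$ if the sheaf is trivial, and $0$ otherwise. So the points of $\GG_m$ together contribute $\gamma_\lambda(u)^{-1}$.

We conclude that the coefficient of $u^{\mu+d}$ in \eqref{prod} is a finite sum of suitably normalized integrals $\int_{\cN_\eta}\cF$. There is one $\eta$ for each contributing class modulo $\pi_1(R)$.

\emph{Step 4: split bundles contribute zero.} Fix a $Q$-bundle $\cE$ which reduces to $T$. Let $\GG_m$ scale $\zeta=z^{-1}$, and lift this action to $\cE$ so that it is trivial on the fiber at $\infty$. The space $V=H^1(\PP^1,\operatorname{ad}\cE)$ has the weights of negative powers of $\zeta$. Regluing $\cE$ along \v Cech representatives gives an equivariant smooth map $V\to\Bun_Q$. Put $\cN_V=\cN_\eta\times_{\Bun_Q}V$.

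A point of $\cN_V$ gives a point of $V$ and a polynomial map $x(\zeta)$ to $X$ of bounded degree, with $x(0)\in X^\circ$. These data form an affine scheme. The remaining datum is the extension of an $H$-bundle across $z=0$. It lies in a bounded closed subset of the affine Grassmannian of $H$, so $\cN_V$ is projective over that affine scheme.

Under $\zeta\mapsto s\zeta$ with $s\to0$, the map $x(\zeta)$ tends to $x(0)$. Hence the attracting locus of $\cN_V$ is exactly the fiber $\Sigma$ over $0\in V$. On the repelling locus $x(\zeta)$ is constant. There all the zeros of $f$ lie at $z=0$, so $f_0=0$ because $\la\lambda_0,d\ra>0$.

The pull-back of $\cF$ to $\cN_V$ is monodromic and is a $*$-extension from $\{f_0\ne0\}$. So its $!$-restriction to the repelling locus vanishes. By Braden's theorem \cite{Br}, the $!$-direct image to the fixed locus of its $*$-restriction to the attracting locus vanishes too. Thus $\int_\Sigma\cF=0$. The part of $\cN_\eta$ lying over $\cE$ is $\Sigma/\operatorname{Aut}\cE$, and $\operatorname{Aut}\cE$ is connected. So this part contributes zero.

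\emph{Step 5: the other bundles are negligible.} In the decomposition $kln$ of Step 1, a bound on the valuation of $f$ relative to $\la\lambda_0,\mu\ra$ confines $lz^{-\mu}$ to a bounded subset of $L(F)$ independent of $\mu$. So at $0$ we may use the translate by $z^\mu$ of one fixed function $\varrho$ on $\bG(F)$.

The $L$-bundle is then obtained from the $R$-bundle by bounded modifications and a twist by $z^\mu$. The twist raises the degree of each root $\alpha$ of $U_Q$ by $|\la\alpha,\mu\ra|$. A $Q$-bundle on $\PP^1$ splits if all these degrees are $\geq-1$. So non-split bundles arise only from a part of $\Bun_R$ whose codimension tends to infinity with $\mu$.

The density $p^{-l(z^\mu)}\nabla_\lambda*\bT_\mu$ has order bounded below independently of $\mu$, as one sees on a normal crossing model. By Step 3, the contribution of the non-split bundles to \eqref{prod} tends to zero.
\end{proof}

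\section{Wall-crossing}\label{S:wall}

\subsection{Proof of Theorem~\ref{main}(1)}\label{finite}
Choose an equivariant log resolution of the divisor of $f$ on $S\times G/B$. Let $K$ exceed all multiplicities of $f$ on it, and all $\la\lambda_0,\alpha^\vee\ra$. Take $n>K$ and $\lambda=\lambda_0/n$. Then the Kummer sheaves have non-trivial monodromy along all boundary divisors. So $\nabla_\lambda*\bT_\mu^{\,j}=\Delta_\lambda*T_\mu^{\,j}$ for all $j$. By \eqref{Zeig} and Proposition~\ref{gamma} we get $\gamma_\lambda=1$. Hence $g_\theta=0$ whenever $\la\lambda_0,\theta\ra>K$, and only finitely many $g_\theta$ are non-zero.

Each coefficient of $\log(Z_X(u)/Z_X(0))$ is a rational function of $t$ whose non-zero poles are zeros of $Z_X(0)$. By M\"obius inversion the $g_\theta$ are rational. Suppose that $g_\theta$ has a non-zero pole, with $\la\lambda_0,\theta\ra$ minimal. For a large prime $\pi$, the coefficient of $u^{\pi\theta}$ in the logarithm is $g_\theta(t^\pi)/\pi$ plus a Laurent polynomial. It has at least $\pi$ distinct non-zero poles, which is impossible. So $g_\theta=\sum_rm(\theta,r)t^r$ is a polynomial. This proves (1). \qed

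Modulo $t^2$, only arcs transversal to a component $D$ of $X\setminus X^\circ$ contribute to $Z_X(u)/Z_X(0)-1$. If $v_D\in\Lambda_X^\vee$ is the valuation of $D$, we get
\begin{equation}\label{div}
\sum_\theta m(\theta,1)u^\theta=\sum_Du^{v_D}.
\end{equation}
In particular $m(\theta,1)\geq0$, so that
$$\gamma_\lambda(u)=\prod_{r,\ \la\lambda,\theta\ra\in\ZZ}\Big(\frac{1-t^{r-1}u^\theta}{1-t^ru^\theta}\Big)^{m(\theta,r)}$$
has no pole at $u=q^\lambda$.

\begin{Prop}\label{jump}
Let $\lambda\in\Lambda_{X,\QQ}$ be dominant. The function $s\mapsto c(\lambda+s\lambda_0)$, $s\in\QQ_{\geq0}$, is a right-continuous step function with a discrete set of jumps. If $\lambda$ is regular, then for small $\epsilon>0$
$$A(\lambda)\,c(\lambda-\epsilon\lambda_0)=\gamma_\lambda(q^\lambda)\,c(\lambda).$$
\end{Prop}

\begin{proof}
The function $f$ has positive multiplicity along every boundary divisor of the log resolution. So \eqref{snc}, \eqref{c} and Lemma~\ref{E}(3) give
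$$c(\lambda+\epsilon\lambda_0)=c(\lambda),\qquad v_0\,c(\lambda-\epsilon\lambda_0)=\Per(\nabla_\lambda;E_\lambda^-).$$
Jumps occur only where one of the finitely many multiplicities in \eqref{snc}, or one of the pairings with a coroot, passes through an integer.

By \eqref{Zeig} and Lemma~\ref{A}(1),
$$\varpi(u)^{-n}Z\big(\nabla_\lambda*\bT_\mu^{\,n}\Psi(\bT_\mu;u);u\big)=Z\big(\nabla_\lambda*\Psi(\bT_\mu;u);u\big).$$
Let $n\to\infty$. By Proposition~\ref{gamma}, the left side tends to $v_0\Psi(\varpi(u);u)\gamma_\lambda(u)$. Now substitute $u=q^\lambda$ and multiply by $c(\lambda)$. By Proposition~\ref{one} and Lemma~\ref{A}(2), the right side becomes
$$\Per\big(\nabla_\lambda;\Psi(\bT_\mu;q^\lambda)E_\lambda\big)=\Psi(\varpi;q^\lambda)\,A(\lambda)\,v_0\,c(\lambda-\epsilon\lambda_0).$$
It remains to divide by $v_0\Psi(\varpi;q^\lambda)$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}(2)}
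Write $k_\alpha=\lfloor\la\lambda,\alpha^\vee\ra\rfloor$ and $n_\theta=\lfloor\la\lambda,\theta\ra\rfloor$, and put
$$b(\lambda)=\prod_{\alpha>0}\frac{(qt^{h_\alpha+1};q)_{k_\alpha}(qt^{h_\alpha-1};q)_{k_\alpha}}{(qt^{h_\alpha};q)_{k_\alpha}^2}\ \prod_{\theta,r}\Big(\frac{(qt^r;q)_{n_\theta}}{(qt^{r-1};q)_{n_\theta}}\Big)^{m(\theta,r)}.$$
This function has all the properties of $c$ listed in Proposition~\ref{jump}, and $b(0)=1$.

Let $\lambda\in\Lambda_X$ be dominant. For large $n$ the weight $\lambda_1=\lambda+n\lambda_0$ can itself play the role of $\lambda_0$. On the segment from $0$ to $\lambda_1$ the factors $\gamma$ do not vanish, so $c(\lambda_1)=c(0)b(\lambda_1)$. Now go back from $\lambda_1$ to $\lambda$ in the direction $-\lambda_0$. Since $A\ne0$, we get $c(\lambda)=c(0)b(\lambda)$.

Take $\varphi=1_{M(O)}$ in Proposition~\ref{one}. We have
$$\chi(\varphi;E_\lambda)=\prod_\sigma\frac{(ty^\sigma;q)_\infty}{(y^\sigma;q)_\infty}\sum_{w\in W}T_wE_\lambda.$$
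This is invariant under the Weyl group of $H$. Hence $D_H^+$ can be replaced in $\Per$ by a constant multiple of $D_H$. Using \eqref{sym} and dividing by the case $\lambda=0$, we obtain
$$\la P_\lambda\ra_X=b(\lambda)\,\frac{Z_X(q^\lambda)}{Z_X(1)}\prod_{\alpha>0}\frac{(1-t^{h_\alpha+1})(1-t^{h_\alpha}q^{k_\alpha})}{(1-t^{h_\alpha})(1-t^{h_\alpha+1}q^{k_\alpha})}
=N_\lambda\prod_{\theta,r}\,[r]_{\la\lambda,\theta\ra}^{\,m(\theta,r)}.$$
If $\lambda\in\Lambda_X\setminus\Lambda_X^+$, then $\la\lambda,v_D\ra<0$ for some $D$, and the product vanishes by \eqref{div}. If $\lambda\notin\Lambda_X$, the period vanishes by Proposition~\ref{one}, applied to the original group $Q$. The theorem is proved. \qed

\section{Examples}\label{S:ex}

\subsection{Trivectors}
Let $G$ be the image of $GL_7$ in $GL(\Lambda^3\CC^7)$. This space is not spherical. It has a relative invariant of degree $7$, and its generic stabilizer is $G_2$. Its zeta function is known \cite{Ig}:
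$$\frac{Z(u)}{Z(0)}=\frac1{(1-tu)(1-t^3u)(1-t^5u)(1-t^4u^2)(1-t^7u^2)}.$$
Corollary~\ref{cor}(1) gives
$$\CT\Big[\frac{D_{GL_7}}{(x_1\cdots x_7)^{3k}}\prod_{a<b<c}\frac{(tx_ax_bx_c;q)_\infty}{(x_ax_bx_c;q)_\infty}\Big]=[1]_k[3]_k[5]_k[4]_{2k}[7]_{2k}\ \CT D_{GL_7}.$$

\subsection{A Cauchy identity for $E_6$}
Let $S$ be the space of Hermitian $3\times3$ matrices over the split octonions, and let $G\subset GL(S)$ be generated by $E_6$ and the scalars. The three principal minors generate $\Lambda_S^+$, and their weights span a saturated lattice. So $(S,B)$ is rigid. Let $u_1,u_2,u_3$ record the valuations of the minors, and put $\tau=t^4$.

We compute $Z_S$ over $\mathbb F((z))$. Let $\mathrm N$ be the octonion norm, and let $0\le\delta\le n$. For random $x\in O$ and $v_1,v_2\in O^8$, a Fourier transform shows that the average of $u^{\val(z^nx-\mathrm N(v_1)-z^\delta\mathrm N(v_2))}$ is
$$\frac{1-t}{1-tu}\Big(1+(1-u^{-1})\sum_{j=1}^nu^j\tau^{\,j+\max(j-\delta,0)}\Big).$$
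Put $a=tu_2$, $b=t\tau u_1u_2$ and $v=\tau u_3$. The case $\delta=n$ shows that the integral of the first two minors is proportional to
$$J(a,b)=\frac{1-t\tau u_1}{(1-tu_1)(1-a)(1-b)}.$$
The general case gives the integral over the last row and column when the upper left block has elementary divisors $z^n,z^{n-\delta}$. Summing the geometric series, we find that $Z_S$ is proportional to
$$\frac{(1-\tau)(1-ab\tau)J(a,b)+(\tau-v)(1-ab\tau v)J(av,bv)}{(1-tu_3)(1-v)(1-abv)}
=\frac{(1-a\tau)(1-b\tau)\,J(av,bv)}{(1-tu_3)(1-a)(1-b)}.$$

Now apply Corollary~\ref{cor}(2). With $\sigma$ running over the $27$ weights of $V_{\omega_1}$, we get
$$\prod_\sigma\frac{(twx^\sigma;q)_\infty}{(wx^\sigma;q)_\infty}=\sum_{\lambda_1\ge\lambda_2\ge\lambda_3\ge0}w^{|\lambda|}\prod_{s\in\lambda}\frac{1-q^{a(s)}t^{4l(s)+1}}{1-q^{a(s)+1}t^{4l(s)}}\ P_{(\lambda_1-\lambda_2)\omega_1+(\lambda_2-\lambda_3)\omega_6}(x),$$
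where $a(s)$ and $l(s)$ are the arm and the leg of the box $s$.

\subsection{The six-dimensional quadric}
The variety $X=SL_3\backslash G_2$ is an affine quadric in $\CC^7$, and its semi-invariant is an isotropic linear form with smooth zero divisor. Counting points gives
$$\frac{Z_X(u)}{Z_X(0)}=\frac{1+t^3u}{1-tu}=\frac{1-t^6u^2}{(1-tu)(1-t^3u)}.$$
So a Macdonald polynomial of $G_2$ has period zero over $SL_3$ unless its weight is a multiple $k\omega$ of the dominant short root. In that case
$$\la P_{k\omega}\ra_X=N_{k\omega}\,\frac{[1]_k[3]_k}{[6]_{2k}}.$$
For $k=1$ this is $(1-t^3)(1+qt^2)/(1-qt^5)$.

\subsection{Structure constants}
Let $Q_1$ be a cominuscule parabolic subgroup, let $Q_2$ be conjugate to its opposite, and let $Q_3=B$. Then $G$ has an open orbit in the triple flag variety, and its complement is a divisor. In types $E_6$ and $E_7$ the weights of $G/L$, for $L$ the Levi subgroup of $Q_1$, span a saturated sublattice of the root lattice. So the stabilizer in the adjoint group is connected and solvable. By Corollary~\ref{cor}(3), every non-zero coefficient in the Macdonald expansion of $P_{a\omega_1}P_{b\omega_6}$ for $E_6$, and of $P_{a\omega_7}P_{b\omega_7}$ for $E_7$, is a finite product of factors $(1-q^it^j)^{\pm1}$.

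\end{document}
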